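\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{conj}[thm]{Conjecture}
\newcommand{\EE}{\mathbb E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cC}{\mathcal C}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tw}{tw}
\DeclareMathOperator{\ex}{ex}

\begin{document}
\title{Coloring edges and triangles in hosts of large girth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study quantitative and density versions of the girth Ramsey theorem of Reiher and R\"odl, which says that every hypergraph has a Ramsey hypergraph of the same girth. For each $g\ge3$ we construct hypergraphs of girth greater than $g$ whose colorings, viewed on a random copy of any small hypergraph of girth greater than $g$, are almost indistinguishable from colorings of a complete hypergraph. This gives a primitive recursive bound for the girth Ramsey theorem and a density version with the optimal threshold. It also gives an explicit bound for coloring triangles in hosts where no two triangles share an edge. The proof is self-contained and uses neither the Hales--Jewett theorem nor the partite construction.
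\end{abstract}
\maketitle

\section{Introduction}

We write $[N]=\{1,\dots,N\}$, and $X^{(k)}$ denotes the family of $k$-subsets of $X$. A \emph{$k$-graph} is a hypergraph whose edges all have $k$ vertices. A \emph{cycle} of length $\ell\ge2$ consists of distinct vertices $v_1,\dots,v_\ell$ and distinct edges $e_1,\dots,e_\ell$ with $v_i,v_{i+1}\in e_i$, indices taken cyclically. The \emph{girth} is the length of a shortest cycle, and a $k$-graph is \emph{linear} if its girth exceeds $2$. Let $t_0(x)=x$, $t_{i+1}(x)=2^{t_i(x)}$ and $\tw(m)=t_m(1)$.

A copy of $F$ in $H$ is \emph{strongly induced} if every edge of $H$ with at least two vertices in the copy is an edge of the copy. For graphs this just means induced. We write $H\to(F)_q$ if every $q$-coloring of $E(H)$ has a monochromatic strongly induced copy of $F$. Extending Ramsey's theorem \cite{Ram}, Deuber \cite{D1}, Erd\H os, Hajnal and P\'osa \cite{EHP} and R\"odl \cite{R} proved that every graph $F$ has such a host $H$. An exponential bound on its order was recently obtained in \cite{ACDFM}; see \cite{CDLRS} for induced copies of hypergraphs.

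One can also color the triangles of a graph \cite{D2,NR75}. Let $\cK_3(F)$ be the $3$-graph formed by the triangles of a graph $F$. Basu, R\"odl and Sales \cite{BRS} studied the quantitative side of this problem, and their main theorem gives a host of triple exponential order whenever $\cK_3(F)$ is linear. That host is a dense random graph. Each of its edges lies in many triangles, although each edge of $F$ lies in at most one.

The problem becomes much harder if the host must be locally as sparse as $F$. Erd\H os \cite{E} asked whether a graph without short cycles always has a Ramsey graph without short cycles. Random hosts work when $F$ is itself a cycle \cite{HKL,HRRS}, but a general $F$ of large girth is too dense to appear in a random graph of large girth. Ne\v set\v ril and R\"odl \cite{NR87} settled the cases of linear hypergraphs and $C_4$-free graphs. The general case is the \emph{girth Ramsey theorem} of Reiher and R\"odl \cite{RR}: every $k$-graph $F$ of girth greater than $g$ has a host $H\to(F)_q$ of girth greater than $g$. Its long proof is a nested induction built on the Hales--Jewett theorem and the partite construction. As far as we know, no primitive recursive bound on the order of $H$ has been established. Our first result provides one. Here and below, $C$ is an absolute constant.

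\begin{thm}\label{thm:ramsey}
Let $k,q\ge2$ and $g\ge3$, and let $F$ be a $k$-graph with $n\ge k$ vertices and girth greater than $g$. There is a $k$-graph $H$ of girth greater than $g$ such that $H\to(F)_q$ and
\[
|V(H)|\le \tw\bigl(t_{\lceil C(k+\log g)\rceil}(nq)\bigr).
\]
\end{thm}

The second result is a density theorem. Let $\pi(F)=\lim_{R\to\infty}\ex(R,F)/\binom Rk$ be the Tur\'an density of $F$. Every $k$-graph $H$ has an $F$-free subgraph with at least $\pi(F)|E(H)|$ edges, as one sees by mapping $H$ randomly into a large extremal $k$-graph. This is sharp even for hosts with the same girth as $F$.

\begin{thm}\label{thm:density}
Let $g\ge3$ and $\eps>0$, and let $F$ be a $k$-graph of girth greater than $g$ with at least one edge. There is a $k$-graph $H$ of girth greater than $g$, with at least one edge, such that every set of at least $(\pi(F)+\eps)|E(H)|$ edges of $H$ contains the edges of a strongly induced copy of $F$.
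\end{thm}

For graphs, this says that the Erd\H os--Stone theorem holds, for induced copies, inside a host with the same girth as $F$. For instance, every $C_4$-free bipartite graph $F$ has a $C_4$-free host in which any $\eps$-fraction of the edges contains $F$.

Both theorems follow from our main result, which transfers statements about complete hypergraphs to hosts of large girth. A random coloring of $[N]^{(k)}$ is \emph{exchangeable} if its distribution is invariant under permutations of $[N]$.

\begin{thm}\label{thm:main}
Let $k\ge2$, $g\ge3$ and $N\ge\max\{k,g\}$. There is a $k$-graph $H$ of girth greater than $g$ with
\[
|V(H)|\le\tw\bigl(t_{\lceil C\log g\rceil}(N)\bigr),
\]
and for every $k$-graph $F$ of girth greater than $g$ with $V(F)\subseteq[N]$ there is a random embedding $\phi_F$ of $F$ onto a strongly induced copy in $H$, such that the following hold.
\begin{enumerate}[label=\upshape(\roman*)]
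\item For every edge $e$ of $F$, the edge $\phi_F(e)$ is uniformly distributed on $E(H)$.
\item For every $q\le N$ and every $\chi\colon E(H)\to[q]$, there is an exchangeable random coloring $\psi\colon[N]^{(k)}\to[q]$ such that, for every $F$, the colorings $\chi\circ\phi_F$ and $\psi|_{E(F)}$ are within total variation distance $1/N$.
\end{enumerate}
\end{thm}

Finally, we return to the graphs considered in \cite{BRS}. In the next statement the case $g=3$ places no condition on cycles.

\begin{cor}\label{cor:triangles}
Let $g\ge3$ and $q\ge2$. Let $F$ be a graph on $n\ge3$ vertices such that $\cK_3(F)$ is linear and $F$ has no cycle whose length lies in $[4,g]$. There is a graph $G$ with the same two properties and at most $\tw(t_{\lceil C\log g\rceil}(nq))$ vertices such that every $q$-coloring of its triangles has an induced copy of $F$ whose triangles all have the same color.
\end{cor}

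Section \ref{sec:outline} outlines the argument and fixes notation. Section \ref{sec:host} constructs the host, and Section \ref{sec:process} proves a regularity lemma and a counting lemma for its colorings. Theorem \ref{thm:main} is proved in Section \ref{sec:main}, and the remaining results are deduced in Section \ref{sec:consequences}.

\section{Proof Outline and Notation}\label{sec:outline}

\subsection{Brief Sketch of Proof of Theorem \ref{thm:main}}
There are three steps.
\begin{enumerate}[label=\upshape(\Roman*)]
\item We build a host of large girth containing random copies of all small $k$-graphs of large girth. These copies are consistent: restricting the random copy of $X$ to a subgraph $D$ that is closed under short paths gives the random copy of $D$ (Lemma \ref{lem:host}). This is a result on extending partial isomorphisms, in the tradition of Hrushovski \cite{Hr} and Herwig and Lascar \cite{HL}. It rests on Otto's acyclic groups \cite{O}.
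\item Given a coloring, we attach labels to vertices by the energy increment of Frieze and Kannan \cite{FK}. After subtracting its mean given the labels, the color of an edge is almost uncorrelated with structures attached to its $k$ vertices separately (Lemma \ref{lem:regularity}).
\item We show that it is then almost uncorrelated with the other edges of $F$ (Lemma \ref{lem:counting}). This is the main new step. We glue many copies of $F$ so that the other edges are heavily shared. They can then display only few color patterns, so any correlation must already be visible on the unshared edges. Each repetition of this argument doubles the distance between the pieces that remain. It plays the role that repeated Cauchy--Schwarz plays in Bergelson's PET induction \cite{B}, but needs only $O(\log g)$ rounds.
\end{enumerate}
The resulting description of colorings by vertex labels and independent edges resembles the representation of exchangeable arrays \cite{A}.

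\subsection{Notation}
Fix $k\ge2$ and $g\ge3$. A $k$-graph is \emph{admissible} if its girth exceeds $g$. Constants in $O(\cdot)$ are absolute.

A \emph{path} of length $\ell\ge1$ is a sequence $v_0,e_1,v_1,\dots,e_\ell,v_\ell$ of distinct vertices and edges with $v_{i-1},v_i\in e_i$. Two different paths with the same ends contain a cycle whose length is at most the sum of their lengths. The \emph{distance} between two vertex-disjoint subgraphs is the least length of a path joining them.

A path is \emph{short} if its length is at most $g/2$. A subgraph $D\subseteq X$ is \emph{convex} if every short path of $X$ with both ends in $D$ lies in $D$. A \emph{convex embedding} is an isomorphism onto a convex subgraph. Convex subgraphs are strongly induced, and convexity is transitive. In an admissible $k$-graph, the following are convex: vertices, edges, unions of components, and unions of convex subgraphs at pairwise distance greater than $g/2$.

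\begin{lemma}\label{lem:amalgam}
Let $X=X_1\cup X_2$, where $X_1$ and $X_2$ are admissible and $D=X_1\cap X_2$ is convex in both. Then $X$ is admissible, and $X_1$ and $X_2$ are convex in $X$.
\end{lemma}

\begin{proof}
Consider a path with both ends in $X_1$, or a cycle not contained in $X_2$. Any maximal run of its edges from $E(X_2)\setminus E(D)$ is a path in $X_2$ with both ends in $D$, and hence is not short. So $X_1$ is convex, and likewise $X_2$. A cycle contained in neither $X_1$ nor $X_2$ has a run of each kind, so its length exceeds $g$.
\end{proof}

\section{Symmetric Hosts of Large Girth}\label{sec:host}

\subsection{Acyclic groups}
The following groups are obtained by Otto's construction \cite{O}. We need property \ref{g:parity} and a bound on the order, so a full proof is given in the Appendix.

\begin{lemma}\label{lem:group}
Let $\Lambda$ be a finite set of letters. Let $\cL$ be a family of subsets of $\Lambda$ that is closed under intersection and contains $\emptyset$ and all singletons. Suppose that every strictly increasing sequence in $\cL$ has at most $d$ terms. Then there is a group $Q$ of order at most $t_{O(d)}(|\cL|+g)$, generated by $\Lambda$ with $x^2=1$ for all $x\in\Lambda$, that has the following properties. Here $Q_\alpha$ is the subgroup generated by $\alpha$.
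\begin{enumerate}[label=\upshape(\alph*)]
\item\label{g:retract} For $\alpha\in\cL$, deleting the letters outside $\alpha$ defines a homomorphism $\rho_\alpha\colon Q\to Q_\alpha$. In particular, $Q_\alpha\cap Q_\beta=Q_{\alpha\cap\beta}$ for $\alpha,\beta\in\cL$.
\item\label{g:parity} Let $\alpha\in\cL$, $x\notin\alpha$ and $h\in Q_\alpha$. The parity of the number of ways to write a word $w$ as $w'xw''$ with $\rho_\alpha(w')=h$ depends only on the value of $w$ in $Q$.
\item\label{g:acyclic} Let $3\le\ell\le g$, $\alpha_i\in\cL$ and $r_i\in Q_{\alpha_i}$, with $r_1\cdots r_\ell=1$. Then $r_i\in Q_{\alpha_{i-1}\cap\alpha_i}Q_{\alpha_i\cap\alpha_{i+1}}$ for some $1<i<\ell$.
\item\label{g:symmetric} Every permutation of $\Lambda$ that preserves $\cL$ induces an automorphism of $Q$.
\end{enumerate}
\end{lemma}

Taking $\alpha=\emptyset$ in \ref{g:parity} shows that the value of a word determines the parity of the number of occurrences of each letter.

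\subsection{Extending partial isomorphisms}
The next lemma is close in spirit to the covering theorems of \cite{O}, and Claim \ref{cl:walk} in its proof is a variant of the main theorem of Auinger, Bitterlich and Otto \cite{ABO}.

\begin{lemma}\label{lem:host}
Let $Z$ be admissible. Let $\cP$ be a finite list of isomorphisms $p\colon D_p\to D'_p$ between convex subgraphs of $Z$, each having at most $d$ vertices. Then there are an admissible $k$-graph $H$, convex embeddings $\phi_\omega\colon Z\to H$ $(\omega\in\Omega)$ whose images cover $H$, and permutations $\sigma_p$ of $\Omega$ such that:
\begin{enumerate}[label=\upshape(\Alph*)]
\item\label{h:link} $\phi_{\sigma_p(\omega)}\circ p=\phi_\omega|_{D_p}$ for all $p\in\cP$ and $\omega\in\Omega$;
\item\label{h:uniform} for $e\in E(Z)$ and uniformly random $\omega$, the edge $\phi_\omega(e)$ is uniform on its support;
\item\label{h:size} $|\Omega|\le t_{O(d)}(|V(Z)|+|\cP|+g)$.
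\end{enumerate}
\end{lemma}

\begin{proof}
Let $V=V(Z)$. Extend each $p$ to a permutation $\hat p$ of $V$, choosing the identity if $p$ is an identity map, and let $\Gamma$ be the group generated by these permutations. For $a\in\Gamma$ and $p\in\cP$ introduce a letter $x_{a,p}$, and set $D(x_{a,p})=a(V(D_p))$. We regard $x_{a,p}$ as an edge joining $a$ to $a\hat p^{-1}$ in a multigraph $\cC$ on $\Gamma$.

For $u\in V$ let $\alpha(u)=\{x:u\in D(x)\}$. Let $\cL$ consist of $\emptyset$, the singletons, and all intersections of one or more of the sets $\alpha(u)$. A nonempty such intersection $\alpha$ is determined by the set $\bigcap_{x\in\alpha}D(x)$, which has at most $d$ elements and grows as $\alpha$ shrinks. Hence strictly increasing sequences in $\cL$ have at most $d+2$ terms. Let $Q$ be given by Lemma \ref{lem:group}.

Every walk in $\cC$ spells a word, and so has a value in $Q$. Let $\Omega\subseteq Q$ be the set of values of walks that start at the identity of $\Gamma$. Then \ref{h:size} holds. The value $\omega$ of such a walk determines how often each edge is used modulo $2$, and therefore determines its endpoint $a_\omega\in\Gamma$. A walk with value $r$ that starts at $a_\omega$ is said to \emph{join} $\omega$ to $\omega r$. Any two elements of $\Omega$ are joined by some walk. An \emph{$\alpha$-walk} is one that uses only letters from $\alpha$. Put $\sigma_p(\omega)=\omega x_{a_\omega,p}$. This is a permutation of $\Omega$, because $a_{\sigma_p(\omega)}=a_\omega\hat p^{-1}$ determines the letter used.

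The vertices of $H$ are the pairs $(\omega,u)\in\Omega\times V$, where $(\omega,u)$ and $(\omega',u)$ are identified if an $\alpha(u)$-walk joins $\omega$ to $\omega'$. We call $u$ the \emph{name} of this vertex. Define the injection $\phi_\omega(v)=(\omega,a_\omega(v))$, and let $H$ be the union of the copies $Z_\omega=\phi_\omega(Z)$. Then \ref{h:link} holds, and all identifications are generated by those in \ref{h:link}.

If a single letter $x$ joins $\omega$ to $\omega'$, then the vertices of $Z_\omega$ with names in $D(x)$ span a common convex subgraph of $Z_\omega$ and $Z_{\omega'}$. Induction along a walk gives the following.
\begin{equation}\label{eq:transport}
\parbox{0.84\textwidth}{If a short path of $Z_\omega$ has ends named $u$ and $u'$, and an $(\alpha(u)\cap\alpha(u'))$-walk joins $\omega$ to $\omega'$, then the path also lies in $Z_{\omega'}$.}
\end{equation}

\begin{claim}\label{cl:walk}
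Let $\omega,\omega'\in\Omega$ and $\alpha,\beta\in\cL$ satisfy $\omega^{-1}\omega'\in Q_\alpha Q_\beta$. Then there is $\omega^*\in\Omega$ that is joined to $\omega$ by an $\alpha$-walk and to $\omega'$ by a $\beta$-walk.
\end{claim}

To prove this, write $\omega^{-1}\omega'=rr'$ with $r\in Q_\alpha$ and $r'\in Q_\beta$, and put $J=rQ_{\alpha\cap\beta}$. Consider the multigraph on $\Gamma\times Q_\alpha$ in which each letter $x$ with ends $b,b'$ joins $(b,h)$ to $(b',h\rho_\alpha(x))$ for every $h$. A walk $w$ joining $\omega$ to $\omega'$ lifts to a walk in this multigraph from $(a_\omega,1)$ to a vertex of $\Gamma\times J$. Compare $w$ with a word for $r$ over $\alpha$ followed by a word for $r'$ over $\beta$. By \ref{g:parity}, every edge with a letter outside $\alpha$ that the lifted walk uses an odd number of times lies inside $\Gamma\times J$.

Let $K$ be the set of vertices reachable from $(a_\omega,1)$ by letters of $\alpha$. If $K$ missed $\Gamma\times J$, the lifted walk would end outside $K$, and so would use some edge leaving $K$ an odd number of times. This edge has a letter outside $\alpha$ and does not lie inside $\Gamma\times J$, a contradiction. So some $\alpha$-walk with value in $J$ joins $\omega$ to an element $\omega^*$, and then $(\omega^*)^{-1}\omega'\in Q_\beta$. When $\beta=\emptyset$ this says that $\omega^*=\omega'$. Applying that special case to $\omega^*$, $\omega'$ and the sets $\beta,\emptyset$ completes the proof of the claim.

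\begin{claim}\label{cl:merge}
Let $P$ be a path of $H$ with both ends in $Z_{\omega_1}$. Suppose that $P$ is divided into consecutive short paths $P_2,\dots,P_\ell$ with $P_i\subseteq Z_{\omega_i}$, where $2\le\ell\le g$. If $\ell=2$, then $P\subseteq Z_{\omega_1}$. If $\ell\ge3$, then two consecutive paths $P_i,P_{i+1}$ lie in a common copy.
\end{claim}

Let $P_i$ run from $y_{i-1}$ to $y_i$, let $u_i$ be the name of $y_i$, and put $\alpha_i=\alpha(u_i)$ and $\omega_{\ell+1}=\omega_1$. Since $y_i$ lies in $Z_{\omega_i}$ and in $Z_{\omega_{i+1}}$, we have $r_i=\omega_i^{-1}\omega_{i+1}\in Q_{\alpha_i}$. Also $r_1\cdots r_\ell=1$. If $\ell=2$, then $r_1\in Q_{\alpha_1\cap\alpha_2}$ by \ref{g:retract}, and we conclude by Claim \ref{cl:walk} and \eqref{eq:transport}. If $\ell\ge3$, take $i$ from \ref{g:acyclic}. Claim \ref{cl:walk} gives $\omega^*$ joined to $\omega_i$ by an $(\alpha_{i-1}\cap\alpha_i)$-walk and to $\omega_{i+1}$ by an $(\alpha_i\cap\alpha_{i+1})$-walk. By \eqref{eq:transport}, $Z_{\omega^*}$ contains both $P_i$ and $P_{i+1}$. This proves Claim \ref{cl:merge}.

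Now take a short path with both ends in a copy, and divide it into as few pieces as possible, each lying in some copy. Claim \ref{cl:merge} shows that it lies in the given copy. So every copy is convex. Next suppose that $H$ has a cycle of length at most $g$. It does not lie in a single copy. Divide it into as few paths $P_1,\dots,P_\ell$ as possible, each lying in a copy, with $P_1$ the longest. Then $P_2,\dots,P_\ell$ are short, and Claim \ref{cl:merge} contradicts the minimality of $\ell$. So $H$ is admissible.

It remains to check \ref{h:uniform}. Fix $\omega_0\in\Omega$ and let $a=a_{\omega_0}$. The permutation $x_{b,p}\mapsto x_{ab,p}$ sends $\alpha(u)$ to $\alpha(a(u))$, so by \ref{g:symmetric} it induces an automorphism $\theta$ of $Q$. The map $\tau(\omega)=\omega_0\theta(\omega)$ permutes $\Omega$, commutes with every $\sigma_p$, and sends $1$ to $\omega_0$. Hence $\phi_\omega(v)\mapsto\phi_{\tau(\omega)}(v)$ is a well-defined automorphism of $H$. It follows that $\phi_1(e)$ and $\phi_{\omega_0}(e)$ have the same probability.
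\end{proof}

We also need a special case in which the bound is much better.

\begin{cor}\label{cor:glue}
Let $X$ be admissible, let $K,s\ge1$, and let $D_1,\dots,D_s$ be convex subgraphs of $X$, any two of which share at most one vertex. Then there is an admissible $X'$ covered by convex embeddings $\phi_\omega\colon X\to X'$ $(\omega\in\Omega)$, with $|\Omega|\le t_{O(1)}(|V(X)|+sK+g)$, such that:
\begin{enumerate}[label=\upshape(\arabic*)]
\item for each $i$ there are at most $|\Omega|/K$ different restrictions $\phi_\omega|_{D_i}$;
\item if $v$ lies in no $D_i$, then $\phi_\omega(v)$ lies in no copy other than the one indexed by $\omega$.
\end{enumerate}
\end{cor}

\begin{proof}
Run the preceding construction with the identity map of each $D_i$ listed $K$ times. Then $\Gamma$ is trivial. For $u\ne u'$, the set $\alpha(u)\cap\alpha(u')$ is either empty or the set of letters of one $D_i$. So strictly increasing sequences in $\cL$ have at most four terms, which gives the bound on $|\Omega|$. The $K$ letters $x$ of $D_i$ are distinct elements of $Q$, and $\phi_{\omega x}$ agrees with $\phi_\omega$ on $D_i$. This gives (1). For (2), note that $\alpha(v)=\emptyset$.
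\end{proof}

\section{Regularity and Counting}\label{sec:process}

\subsection{Processes}
A coloring of our host will give rise to an object of the following kind.

\begin{definition}
An \emph{$m$-process} assigns to each admissible $k$-graph $X$ with at most $m$ vertices a random \emph{state}. A state is a coloring of $E(X)$ by $[q]$ together with a labeling of $V(X)$ by a fixed finite set. We require that, for every convex embedding $X\to X'$, the state of $X'$ pulls back to one with the same distribution as the state of $X$.
\end{definition}

For $D\subseteq X$, a \emph{$D$-function} is a function of the colors and labels on $D$ with values in $[-1,1]$. Expectations of products of such functions do not change when $X$ is convexly embedded in a larger $k$-graph.

For the $k$-graph consisting of a single edge, let $W_c(\xi_1,\dots,\xi_k)$ be the conditional probability that the edge has color $c$, given that its vertices have labels $\xi_1,\dots,\xi_k$. We set $W_c=1/q$ on tuples of probability zero. The function $W_c$ is symmetric. For an edge $e$ of any $X$, let $W_c(e)$ be its value at the labels of $e$, and define the $e$-function
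\[
f_c(e)=\mathbf 1[e\text{ has color }c]-W_c(e).
\]

\begin{definition}
A \emph{probe} is an admissible $k$-graph $U=e\cup L_1\cup\dots\cup L_k$, where $e=\{v_1,\dots,v_k\}$ is an edge, $v_i\in V(L_i)$, and $L_i\cap L_j=D$ for all $i\ne j$. Here $D$ is a convex, possibly empty, subgraph of $U$ that is disjoint from $e$ and at distance greater than $g$ from it. A process is \emph{$y$-regular} if
\[
\bigl|\EE[f_c(e)\Phi_1\cdots\Phi_k]\bigr|<1/y
\]
for every color $c$, every probe with at most $y$ vertices, and all $L_i$-functions $\Phi_i$.
\end{definition}

\begin{lemma}[Regularity Lemma]\label{lem:regularity}
Let $m\ge y\ge k$. For every $(2y)^{y^2}m$-process with a single label, there is a $y$-regular $m$-process with at most $2^{ky^2}$ labels in which the coloring of each $X$ has the same distribution as before.
\end{lemma}

\begin{proof}
Suppose that an $M$-process is not $y$-regular, as witnessed by $c$, $U$ and $\Phi_1,\dots,\Phi_k$. The expectation is linear in each $\Phi_i$, so we may assume that these functions take values $\pm1$.

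Given an admissible $X$, form $X*U$ from the disjoint union $X\sqcup D$ as follows. For each $v\in V(X)$ and $i\in[k]$, attach a new copy $L_{i,v}$ of $L_i$ along $\{v\}\sqcup D$, with $v$ in the role of $v_i$. The subgraph $\{v_i\}\sqcup D$ is convex in $L_i$, and $\{v\}\sqcup D$ is convex in $X\sqcup D$. By repeated use of Lemma \ref{lem:amalgam}, $X*U$ is admissible and contains $X\sqcup D$ as a convex subgraph. It has at most $2y|V(X)|$ vertices.

Suppose that $X$ is convex in $X'$. Then $X'*U$ is obtained from $X*U$ by first attaching $X'\sqcup D$ along $X\sqcup D$, and then attaching further copies of the $L_i$. So $X*U$ is convex in $X'*U$. Similarly, $e*U$ is obtained from $U$ by attaching further copies of the $L_i$, so $U$ is convex in $e*U$.

Define a new state on $X$ by sampling the old state on $X*U$ and appending the signs $\Phi_1(L_{1,v}),\dots,\Phi_k(L_{k,v})$ to the label of each $v\in V(X)$. By the previous paragraph, this is an $\lfloor M/2y\rfloor$-process with unchanged distributions of colors. Let $W'_c$ denote its conditional probabilities. On $e*U$, the product $\prod_i\Phi_i(L_{i,v_i})$ is a function of the new labels of $e$, so
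\[
\frac1y\le\Bigl|\EE\Bigl[(W'_c(e)-W_c(e))\prod_i\Phi_i(L_{i,v_i})\Bigr]\Bigr|\le\bigl(\EE W'_c(e)^2-\EE W_c(e)^2\bigr)^{1/2}.
\]
Refining the labels decreases none of the terms of $\sum_c\EE W_c(e)^2$, so this sum increases by at least $1/y^2$. As it lies in $(0,1]$, we reach a $y$-regular process in fewer than $y^2$ steps.
\end{proof}

\subsection{Eliminating shared variables}

\begin{lemma}\label{lem:eliminate}
Let $s\ge1$, $0<\eps\le1$, $K\ge8s/\eps^2$ and $|\Omega|=M\ge1$. Let $Y_\omega$ and $\Phi_{i,\omega}$ $(\omega\in\Omega$, $i\in[s])$ be random variables with values in $[-1,1]$. Suppose that for each $i$ there is a partition of $\Omega$ into at most $M/K$ classes such that the variables $\Phi_{i,\omega}$ coincide within each class. Suppose also that $\EE[Y_\omega\prod_i\Phi_{i,\omega}]$ does not depend on $\omega$ and has absolute value at least $\eps$. Then there is a nonempty $I\subseteq\Omega$ with
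\[
\Bigl|\EE\prod_{\omega\in I}Y_\omega\Bigr|\ge2^{-M}.
\]
\end{lemma}

\begin{proof}
Replacing every $Y_\omega$ by $-Y_\omega$ if necessary, assume that the common expectation is at least $\eps$. The sum $\sum_\omega Y_\omega\prod_i\Phi_{i,\omega}$ is affine in each of the at most $sM/K$ class variables. Hence it is at most $\max_{w\in\mathcal W}\sum_\omega w_\omega Y_\omega$, where $\mathcal W\subseteq\{\pm1\}^\Omega$ is the set of vectors $(\prod_i\Phi_{i,\omega})_\omega$ obtained by assigning signs to the class variables. We have $|\mathcal W|\le2^{sM/K}\le e^{\eps^2M/8}$.

Put $\theta=\eps/2$. Since $1+z\ge e^{z-z^2}$ for $|z|\le1/2$, Jensen's inequality gives
\[
\EE\sum_{w\in\mathcal W}\prod_\omega(1+\theta w_\omega Y_\omega)\ge\EE\exp\Bigl(\theta\max_{w\in\mathcal W}\sum_\omega w_\omega Y_\omega-\theta^2M\Bigr)\ge e^{\eps^2M/4}.
\]
If no suitable $I$ exists, then expanding the products shows that the left side is at most $2|\mathcal W|$. This gives $e^{\eps^2M/8}\le2$, which is false because $M\ge K\ge8/\eps^2$.
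\end{proof}

Iterating this lemma moves a subgraph away from everything that it is correlated with.

\begin{lemma}\label{lem:separate}
For every $x\ge\max\{k,g\}$ there is $y\le t_{O(\log g)}(x)$ such that the following holds in every $y$-process. Let $X$ be admissible with at most $x$ vertices, and let $T,D_1,\dots,D_s$ be distinct nonempty convex subgraphs. Suppose that $T$ is vertex-disjoint from every $D_i$, and that any two of the $D_i$ share at most one vertex. Let $\Psi$ be a $T$-function and $\Phi_i$ a $D_i$-function, with
\[
\bigl|\EE[\Psi\,\Phi_1\cdots\Phi_s]\bigr|\ge1/x.
\]
Then there is a disjoint union of copies $T_1,\dots,T_j$ of $T$, with $j\ge1$ and at most $y$ vertices in total, on which $|\EE[\Psi(T_1)\cdots\Psi(T_j)]|\ge1/y$.
\end{lemma}

\begin{proof}
If $s=0$ there is nothing to prove. Otherwise $1\le s\le x^2$. Suppose that $T$ is at distance at least $r$ from every $D_i$; we may always take $r=1$. Apply Corollary \ref{cor:glue} with $K=8x^4$. All copies of $X$ in $X'$ are convex, so their states have the same distribution. By Lemma \ref{lem:eliminate}, the subgraphs $T_\omega=\phi_\omega(T)$ satisfy
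\[
\Bigl|\EE\prod_{\omega\in I}\Psi(T_\omega)\Bigr|\ge2^{-|\Omega|}
\]
for some nonempty $I\subseteq\Omega$.

The $T_\omega$ are convex in $X'$, and they are disjoint by property (2) of Corollary \ref{cor:glue}. We claim that their pairwise distances are at least $2r$. Call a vertex of $X'$ \emph{shared} if it is an image of a vertex of some $D_i$. All edges through an unshared vertex belong to the unique copy containing that vertex. So a path from $T_\omega$ to another $T_{\omega'}$ must visit a shared vertex, and it stays in $\phi_\omega(X)$ until it first does so. This takes at least $r$ steps. The same holds from the other end, which proves the claim.

If $|I|=1$, we are done. Otherwise, let one of the $T_\omega$ with $\omega\in I$ be the new $T$, and let the others be the new $D_i$. The hypotheses now hold in $X'$, with $x$ replaced by a number at most $t_{O(1)}(x)$ and $r$ replaced by $2r$. After $\lceil\log_2g\rceil$ rounds, the copies of $T$ have pairwise distance at least $g$. Their union is then a convex subgraph isomorphic to their disjoint union, and the lemma follows.
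\end{proof}

\subsection{Counting Lemma}

\begin{lemma}[Counting Lemma]\label{lem:counting}
For every $x\ge\max\{k,g\}$ there is $y\le t_{O(\log g)}(x)$ such that the following holds in every $y$-regular $y$-process. Let $F$ be admissible with at most $x$ vertices, let $e\in E(F)$, and let $\Phi_{e'}$ be an $e'$-function for each other edge $e'$. Then, for every color $c$,
\[
\Bigl|\EE\Bigl[f_c(e)\prod_{e'\ne e}\Phi_{e'}\Bigr]\Bigr|<1/x.
\]
\end{lemma}

\begin{proof}
Suppose that the inequality fails. We will find a probe that violates regularity. Write $e=\{v_1,\dots,v_k\}$, and let the \emph{star} $S_i$ consist of $v_i$ and all edges other than $e$ that contain $v_i$. The stars are vertex-disjoint because $F$ has no cycle of length at most $3$. They are convex because any two vertices of $S_i$ are joined within $S_i$ by a path of length at most $2$, and $\lfloor g/2\rfloor+2\le g$.

\medskip\noindent\emph{An auxiliary $k$-graph.}
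Let $K=8kx^2$. There is a $k$-partite $k$-graph $B_0$ of girth greater than $g+1$ with at most $n_0=(2kK)^{g+2}$ vertices in each part and at least $Kn_0$ edges. Indeed, take parts of size $n_0$ and keep each transversal $k$-set with probability $2K/n_0^{k-1}$. The expected number of edges is $2Kn_0$, and the expected number of cycles of length $\ell$ is at most $(2kK)^\ell$. Now delete an edge from each cycle of length at most $g+1$, and discard isolated vertices.

We pass to a homology cover, which is a standard way to create walls (see \cite{AGS}). Let $B$ have vertex set $V(B_0)\times\mathbb Z_k^{E(B_0)}$. For each edge $b=\{u_1,\dots,u_k\}$ of $B_0$, with $u_i$ in the $i$-th part, and each $z\in\mathbb Z_k^{E(B_0)}$, include the \emph{lift}
\[
\{(u_i,\ z+i\cdot\mathbf 1_b):i\in[k]\}.
\]
The incidence graph of $B$ is a covering of that of $B_0$, so paths project to non-backtracking walks. Hence $B$ has girth greater than $g+1$, and distinct lifts of the same edge are disjoint and at distance greater than $g$. Each part of $B$ has at most $|E(B)|/K$ vertices, and $|E(B)|\le t_{O(1)}(x)$.

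\medskip\noindent\emph{Gluing along the stars.}
Take a copy $F_\beta$ of $F$ for each $\beta\in E(B)$. Whenever two edges of $B$ share their vertex in the $i$-th part, identify the two copies of $S_i$. Call the result $X$. The copies of $e$ form a subgraph of $X$ that we identify with $B$.

Any $g$ edges of $B$ can be ordered so that each meets the union of the earlier ones in at most one vertex. By Lemma \ref{lem:amalgam}, the union of any $g$ copies $F_\beta$ is therefore admissible and contains each of them as a convex subgraph. It follows that $X$ is admissible and that every $F_\beta$ is convex in $X$.

We check that $B$ is convex in $X$ as well. Otherwise some short path has both ends in $B$ and uses no edge of $B$. Its first and last edges belong to two different, and hence disjoint, stars of $X$. So between them it has a subpath that uses no star edge, has both ends in stars, and has no inner vertex in a star. This subpath lies in a single $F_\beta$, where its ends are also joined by a path of length at most $3$ in $e\cup S_1\cup\dots\cup S_k$. Thus it has length at least $g-2$, and the whole path has length at least $g$, a contradiction.

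\medskip\noindent\emph{Removing the other edges.}
Call an edge of $X$ \emph{outer} if it belongs neither to $B$ nor to a star. In the copy $F_\beta$, let $\Phi_{i,\beta}$ be the product of the functions on the edges of $S_i$. Let $Y_\beta$ be the product of $f_c(\beta)$ and the functions on the outer edges. Lemma \ref{lem:eliminate} gives a nonempty $I\subseteq E(B)$ with
\[
\Bigl|\EE\prod_{\beta\in I}Y_\beta\Bigr|\ge2^{-|E(B)|}.
\]
This product equals the $B$-function $\Psi=\prod_{\beta\in I}f_c(\beta)$ times functions on outer edges. The outer edges are convex, are disjoint from $B$, and pairwise share at most one vertex. So Lemma \ref{lem:separate} applies with $T=B$. It gives $y\le t_{O(\log g)}(x)$ and a disjoint union $U$ of copies $B_1,\dots,B_j$ of $B$, with at most $y$ vertices, such that
\begin{equation}\label{eq:union}
\bigl|\EE[\Psi(B_1)\cdots\Psi(B_j)]\bigr|\ge1/y.
\end{equation}

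\medskip\noindent\emph{The probe.}
Choose an edge $e^*\in I$ in $B_1$, and let $b$ be the edge of $B_0$ that it lifts. Let $D$ be the union of $B_2,\dots,B_j$ and all the other lifts of $b$ in $B_1$. Then $D$ is convex in $U$ and at distance greater than $g$ from $e^*$.

Consider the coordinate $z_b\in\mathbb Z_k$ of a vertex $(u,z)$ of $B_1$. It takes all $k$ values on $e^*$, and it is constant on every edge that is not a lift of $b$. Let $L_i$ consist of $D$ together with the vertices and edges of $B_1$ on which this coordinate has the same value as at the $i$-th vertex of $e^*$. Then $U=e^*\cup L_1\cup\dots\cup L_k$ is a probe. Every factor in \eqref{eq:union} other than $f_c(e^*)$ is an $L_i$-function for some $i$. So \eqref{eq:union} contradicts $y$-regularity.
\end{proof}

Lemma \ref{lem:separate} also shows that the labels hardly notice the edges.

\begin{lemma}\label{lem:labels}
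For every $x\ge\max\{k,g\}$ there is $y\le t_{O(\log g)}(x)$ such that the following holds in every $y$-process. Let $F$ be admissible with at most $x/2$ vertices. Then the probabilities of any given labeling of $V(F)$ in $F$ and in the edgeless $k$-graph on $V(F)$ differ by at most $|V(F)|/x$.
\end{lemma}

\begin{proof}
Add to $F$ an isolated vertex $v'$ for each $v\in V(F)$. In the product of indicators that describes the labeling, replace $v$ by $v'$ one vertex at a time. Each step changes the expectation by $\EE[\Psi\prod_i\Phi_i]$, where
\[
\Psi=\mathbf 1[v\text{ has label }\xi]-\mathbf 1[v'\text{ has label }\xi]
\]
for some $\xi$, and the $\Phi_i$ are functions of other single vertices. If this change had absolute value at least $1/x$, then Lemma \ref{lem:separate} with $T=\{v,v'\}$ would give $\EE[\Psi(T_1)\cdots\Psi(T_j)]\ne0$ on $2j$ isolated vertices. But swapping the two vertices of $T_1$ preserves the distribution and changes the sign of the product.
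\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

We first fix the parameters. Put $x=2N^{N^2+3}$, and let $y\ge k$ be given by Lemma \ref{lem:counting} for $x$. Put $x'=2N^2\,2^{ky^2N}$, and let $y'\ge\max\{y,N\}$ be given by Lemma \ref{lem:labels} for $x'$. Finally, set
\[
m=(2y)^{y^2}y'\le t_{O(\log g)}(N).
\]

Let $Z$ be the disjoint union of all admissible $k$-graphs whose vertex set is $[j]$ for some $j\le m$. Let $\cP$ list all convex embeddings between these $k$-graphs, viewed as isomorphisms between convex subgraphs of $Z$. Then $|V(Z)|$ and $|\cP|$ are at most $t_{O(1)}(m)$. Lemma \ref{lem:host} gives an admissible $H$ with
\[
|V(H)|\le t_{O(m)}(m)\le\tw\bigl(t_{O(\log g)}(N)\bigr).
\]

Choose $\omega\in\Omega$ uniformly at random. For an admissible $X$ with at most $m$ vertices, identify $X$ with one of the listed $k$-graphs and put $\phi_X=\phi_\omega|_X$. This is a convex embedding, so its image is strongly induced. By \ref{h:link}, for every convex embedding $\iota\colon X\to X'$, the maps $\phi_{X'}\circ\iota$ and $\phi_X$ have the same distribution. In particular, all edges of $Z$ have identically distributed images. Since the copies of $Z$ cover $H$, property \ref{h:uniform} gives (i).

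Now let $\chi\colon E(H)\to[q]$ with $q\le N$. The colorings $\chi\circ\phi_X$ form an $m$-process with a single label. Lemma \ref{lem:regularity} turns it into a $y$-regular $y'$-process with at most $2^{ky^2}$ labels. To define $\psi$, sample the labels of this process on the edgeless $k$-graph with vertex set $[N]$. Then color each $e\in[N]^{(k)}$ independently, using color $c$ with probability $W_c(e)$. This coloring is exchangeable.

Let $F$ be admissible with $V(F)\subseteq[N]$. Since $F$ is linear, it has at most $N^2$ edges. Fix $\kappa\colon E(F)\to[q]$. Replace the factors $\mathbf 1[e\text{ has color }\kappa(e)]$ by $W_{\kappa(e)}(e)$ one at a time, applying Lemma \ref{lem:counting} at each step. This gives
\[
\Bigl|\mathbb P(\chi\circ\phi_F=\kappa)-\EE\prod_{e\in E(F)}W_{\kappa(e)}(e)\Bigr|\le\frac{N^2}{x},
\]
where the labels are sampled on $F$. There are at most $N^{N^2}$ choices of $\kappa$. So $\chi\circ\phi_F$ is within total variation distance $1/(2N)$ of the coloring obtained by sampling labels on $F$ and then coloring the edges independently according to the $W_c$.

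By Lemma \ref{lem:labels}, sampling the labels on the edgeless $k$-graph instead changes this distribution by at most $2^{ky^2N}N/x'=1/(2N)$. The resulting coloring is distributed as $\psi|_{E(F)}$. This proves (ii). \qed

\section{Proofs of Theorems \ref{thm:ramsey} and \ref{thm:density} and Corollary \ref{cor:triangles}}\label{sec:consequences}

In the first two proofs we take $V(F)=[n]$.

\begin{proof}[Proof of Theorem \ref{thm:ramsey}]
Let $R$ be the $q$-color Ramsey number of the complete $k$-graph on $n$ vertices. By Erd\H os and Rado \cite{ER}, $R\le t_{O(k)}(nq)$. Apply Theorem \ref{thm:main} with $N=R^n+q+g$. The resulting $H$ has the required order.

Given $\chi$, let $\psi$ be as in (ii). Some $n$-subset of $[R]$ is always monochromatic under $\psi$. By exchangeability, $[n]$ is monochromatic with probability at least $R^{-n}>1/N$. Hence $\phi_F(F)$ is monochromatic under $\chi$ with positive probability.
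\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:density}]
We may assume that $\eps\le1$. Choose $R\ge n$ with $\ex(R,F)\le(\pi(F)+\eps/4)\binom Rk$, and apply Theorem \ref{thm:main} with $N>g+4R^n/\eps$. Color the given edges of $H$ red and the others blue, and let $\psi$ be as in (ii).

By (i) and (ii) for a single edge, each $k$-set is red under $\psi$ with probability at least $\pi(F)+3\eps/4$. So with probability at least $\eps/2$, the red density on $[R]$ exceeds $\pi(F)+\eps/4$, and then $[R]$ contains a red copy of $F$. By exchangeability, $\psi$ is red on $E(F)$ with probability at least $\eps/(2R^n)>1/N$. Hence $\phi_F(F)$ is red with positive probability.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:triangles}]
Form a $3$-graph $\hat F$ from $\cK_3(F)$ by adding, for each edge $uv$ of $F$ that lies in no triangle, a triple consisting of $u$, $v$ and a new vertex. Every edge of $F$ lies in exactly one triple, so $\hat F$ is linear. It has no cycle of length $3$, because every triangle of $F$ is itself a triple. A longer cycle of $\hat F$ gives a cycle of the same length in $F$. So $\hat F$ has girth greater than $g$ and at most $n^2$ vertices.

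Let $H\to(\hat F)_q$ be given by Theorem \ref{thm:ramsey}, and let $G$ be the graph of all pairs covered by a triple of $H$. Since $H$ has no cycle of length $2$ or $3$, we have $\cK_3(G)=H$, and this is linear. Suppose that $G$ has a cycle whose length lies in $[4,g]$. Merging consecutive edges that lie in the same triple gives a cycle of $H$ of length between $2$ and $g$, which is impossible. Finally, a monochromatic strongly induced copy of $\hat F$ in $H$ gives an induced copy of $F$ in $G$ whose triangles all have the same color.
\end{proof}

\section{Concluding remarks}

The assumption $g\ge3$ is used in Lemma \ref{lem:counting} to make the stars disjoint and convex, and we have not treated linear hypergraphs that contain cycles of length $3$. Reiher and R\"odl \cite{RR} also prove that their hosts are locally forests of copies of $F$, which we do not claim here.

Our bound is not a tower of fixed height. For fixed $g$, however, everything in Section \ref{sec:process} is bounded by such a tower. The loss comes from the final use of Lemma \ref{lem:group}, where each vertex in the domain of a partial isomorphism costs a bounded number of exponentials. We expect that this can be avoided.

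\begin{conj}
For all $k\ge2$ and $g\ge3$ there is $h=h(k,g)$ such that the $k$-graph $H$ in Theorem \ref{thm:ramsey} can be chosen with at most $t_h(nq)$ vertices.
\end{conj}

\appendix
\section{Proof of Lemma \ref{lem:group}}

We define groups $Q_\delta$ for $\delta\in\cL$ by recursion on inclusion. Each $Q_\delta$ is generated by the letters of $\delta$, which are involutions. We maintain the following property.
\begin{equation}\label{eq:star}
\parbox{0.84\textwidth}{For every $\beta\in\cL$ with $\beta\subseteq\delta$, including the letters of $\beta$ defines a homomorphism $Q_\beta\to Q_\delta$, and deleting the letters outside $\beta$ defines a homomorphism $Q_\delta\to Q_\beta$.}
\end{equation}
The composition of these maps is the identity, so $Q_\beta$ is a subgroup of $Q_\delta$. Moreover $Q_\beta\cap Q_{\beta'}=Q_{\beta\cap\beta'}$ inside $Q_\delta$, since deleting the letters outside $\beta$ fixes the elements of $Q_\beta$ and turns a word over $\beta'$ into a word over $\beta\cap\beta'$. To start, let $Q_\emptyset$ be trivial and let $Q_{\{x\}}$ have order $2$.

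\medskip\noindent\emph{Chains.}
Let $\alpha_1,\dots,\alpha_\ell\in\cL$, with $1\le\ell\le g$, be sets whose groups are already defined. A \emph{chain} on these sets is formed as follows. Take disjoint \emph{pieces} $C_1,\dots,C_\ell$, where $C_i$ is a copy of $Q_{\alpha_i}$. For each $i<\ell$ choose $a_i\in C_i$ and $b_{i+1}\in C_{i+1}$, and identify $a_ih$ with $b_{i+1}h$ for all $h\in Q_{\alpha_i\cap\alpha_{i+1}}$. We require the two identified cosets in each middle piece to be disjoint. Thus only consecutive pieces meet.

A letter $x$ acts on a point of the chain by right multiplication within any piece $C_i$ that contains the point and has $x\in\alpha_i$. If there is no such piece, $x$ fixes the point. This action is well defined, and $x^2$ acts trivially.

For $|\delta|\ge2$, let $Q_\delta$ be the permutation group generated by the letters of $\delta$ acting on the disjoint union of all chains on members of $\cL$ properly contained in $\delta$.

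\medskip\noindent\emph{Verifying \eqref{eq:star}.}
Let $\beta\in\cL$ with $\beta\subsetneq\delta$. The chain with the single piece $Q_\beta$ gives the deletion homomorphism. For the inclusion homomorphism, we must show that a word over $\beta$ that is trivial in $Q_\beta$ acts trivially on every chain. This is clear if $|\beta|\le1$, so assume that $|\beta|\ge2$.

Partition each piece $C_i$ into left cosets of $Q_{\alpha_i\cap\beta}$, which we call \emph{blocks}. A block of $C_i$ meets $C_i\cap C_{i+1}$ either not at all or in one coset of
\[
Q_{\alpha_i\cap\beta}\cap Q_{\alpha_i\cap\alpha_{i+1}}=Q_{\alpha_i\cap\alpha_{i+1}\cap\beta}.
\]
Such a coset lies in a single block of $C_{i+1}$. The same holds with $i$ and $i+1$ exchanged. Therefore each orbit of the letters of $\beta$ consists of one block from each piece in an interval of pieces, and it is itself a chain on the corresponding sets $\alpha_i\cap\beta$.

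If all these sets are proper subsets of $\beta$, then the orbit is one of the chains that define $Q_\beta$. Otherwise one of its blocks is a copy of $Q_\beta$. That block is closed under all letters of $\beta$, so it is the whole orbit. In both cases our word acts trivially on the orbit, which proves \eqref{eq:star}.

\medskip\noindent\emph{The group $Q$.}
Let $Q$ be the permutation group generated by all letters acting on the disjoint union of all chains on members of $\cL$. The argument just given shows that each $Q_\alpha$ is a subgroup of $Q$ and that \ref{g:retract} holds. Property \ref{g:symmetric} holds because the construction involves no choices.

For \ref{g:parity}, consider the chain on $\alpha,\{x\},\alpha$ whose points are $Q_\alpha\times\{0,1\}$ and in which $x$ swaps $(1,0)$ with $(1,1)$. A word $w$ sends $(h^{-1},0)$ to a point whose second coordinate is the parity in question.

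For \ref{g:acyclic}, suppose that no suitable $i$ exists. Take pieces $C_i=Q_{\alpha_i}$ and identify $r_ih\in C_i$ with $h\in C_{i+1}$ for all $h\in Q_{\alpha_i\cap\alpha_{i+1}}$. Our assumption says exactly that the two identified cosets in each middle piece are disjoint, so this is a chain. The product $r_1\cdots r_\ell$ sends $1\in C_1$ to $r_\ell\in C_\ell$. Since $\ell\ge3$, the pieces $C_1$ and $C_\ell$ are disjoint. Hence $r_1\cdots r_\ell\ne1$, a contradiction.

Finally, suppose that the groups used at some stage have order at most $y$, where $y\ge|\cL|+g$. There are at most $y^{O(g)}$ chains, each with at most $gy$ points. So the group defined at that stage has order at most $(y^{O(g)})!\le t_{O(1)}(y)$. The recursion has depth at most $d+1$, which gives $|Q|\le t_{O(d)}(|\cL|+g)$. \qed

\end{document}
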